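\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\arccot}{\operatorname{arccot}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sk}{\mathsf k}
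\newcommand{\pw}{\mathfrak p}

\title[Almost Type I Singularities for the Euler Equations]{Almost Type I Singularity Formation\\for the Three-Dimensional Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct smooth solutions of the unforced incompressible Euler
equations on $\T$ whose vorticity blows up at a time $T$ at the rate
$(T-t)^{-1+o(1)}$. No slower power is compatible with the
Beale--Kato--Majda criterion. The velocity gradient stays bounded in
$L^r$ for every finite $r$, the singularity forms at one prescribed
point, and the initial data are dense in $W^{1,r}$. The proof is a
cascade of Craik--Criminale waves. At each stage three nearly parallel
waves reproduce an explicit planar flow on a shorter time scale.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

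Smooth divergence-free data on $\T=\R^3/\mathbb Z^3$ determine a unique
maximal smooth solution of the incompressible Euler equations
\begin{equation}\label{eq:euler}
 \partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \diver u=0;
\end{equation}
see~\cite{EM}. By the criterion of Beale, Kato and Majda~\cite{BKM},
if its lifespan $T$ is finite, then
$\int_0^T\norm{\curl u(t)}_{L^\infty}\dd t=\infty$. The vorticity of a
singular solution is therefore never $O((T-t)^{-\gamma})$ with
$\gamma<1$; quantitative lower bounds are given in~\cite{IK}. Growth of
order $(T-t)^{-1}$ is called Type~I. The purpose of this paper is to
show that the exponent one is attained by smooth data, with no force and
no boundary.

Type~I singularities are known for rough data and for domains with
boundary. Elgindi~\cite{Elgindi} constructed self-similar blow-up from
$C^{1,\alpha}$ velocities with small $\alpha$, and Shkoller~\cite{Shkoller},
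Chen~\cite{Chen} and Shao, Wei, Zhang and Zhang~\cite{SWZZ} reached
every $\alpha<1/3$. Chen and Hou~\cite{ChenHou} obtained nearly
self-similar blow-up from smooth data at the wall of a cylinder.

Interior singularities from smooth data have been obtained by
multiscale cascades, a method introduced by C\'ordoba,
Mart\'inez-Zoroa and Zheng~\cite{CMZZ,CMZ}. Alp\"oge and
Buckmaster~\cite{AB} treated the Euler equations with a smooth force.
Blow-up without force was proved on $\R^3$ by OpenAI~\cite{OpenAI}
(see also the exposition~\cite{Zheng}) and on $\T$ by Alp\"oge,
Buckmaster and Coiculescu~\cite{ABC}. The solution of~\cite{ABC} has
bounded velocity and is singular only at the origin. Axisymmetric
examples were then found by Shao, Wei and Zhang~\cite{SWZ}; see
also~\cite{Cyl}. To our knowledge, no upper bound by any power of
$(T-t)^{-1}$ has been proved for the vorticity of these solutions.

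\begin{theorem}\label{thm:main}
Let $v\in C^\infty(\T;\R^3)$ be divergence free, and let $x_*\in\T$,
$1\le r_0<\infty$ and $\eta>0$. For every sufficiently small $T>0$
there is a divergence-free $u_0\in C^\infty(\T;\R^3)$ whose maximal
smooth solution $u$ of \eqref{eq:euler} has lifespan exactly $T$ and
the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There is a particle trajectory $x(t)\to x_*$ such that, for $t$
close to $T$,
\begin{equation}\label{eq:rate}
 \frac{e^{-C\sqrt{L\log L}}}{T-t}\le|\curl u(t,x(t))|
 \le2\norm{\nabla u(t)}_{L^\infty}\le\frac{e^{C\sqrt{L\log L}}}{T-t},
 \qquad L=\log\frac1{T-t}.
\end{equation}
The constant $C$ is absolute.
\item The solution belongs to $C([0,T];W^{1,r}(\T))$ for every
$r<\infty$, and $\sup_t\norm{u(t)-v}_{W^{1,r_0}}\le\eta$.
\item As $t\uparrow T$, the fields $u(t)$ and $\partial_tu(t)$ have
limits in $C^m(K)$ for all $m$ and all compact
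$K\subset\T\setminus\{x_*\}$.
\end{enumerate}
If $v$ is odd and $x_*=0$, then $u$ can be taken odd, with $x(t)\equiv0$.
\end{theorem}

\begin{remark}
The case $v=0$, $x_*=0$ contains \cite[Theorem~1.1]{ABC}. The
exponents in Theorem~\ref{thm:main} are optimal. The vorticity lies in
$L^q_tL^\infty_x$ for every $q<1$ and in $L^\infty_tL^r_x$ for every
$r<\infty$, and the velocity is bounded in $C^\alpha$ for every
$\alpha<1$. The endpoints $q=1$, $r=\infty$ and a Lipschitz bound are
excluded by~\cite{BKM}. Data with arbitrarily short lifespan are dense
in $C^\alpha$ among smooth divergence-free fields, and local
well-posedness excludes this in $C^{1,\alpha}$. We do not prove an
exact Type~I bound, and we make no claim about stability.
\end{remark}

\subsection{Amplification and the time scale}

Let $M(t)$ be the velocity gradient along a particle. A localized
oscillation with wave vector $k$ and amplitude $a$ adds the shear
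$a\otimes k$ to $M$, where $(k,a)$ solves the equations of Craik and
Criminale~\cite{CC}. Two numbers describe this shear: its
\emph{strength} $\sigma=|k||a|$ and its \emph{coupling}
$\nu=k\cdot Ma/\sigma$, which is the rate at which it turns in its own
plane. When $\sigma\gg\nu>0$, it amplifies further oscillations at a
rate comparable to $\sqrt{\sigma\nu}$. The next wave can then start so
small that the initial velocity remains smooth.

In~\cite{OpenAI,ABC} the couplings at the activation times stay of
order one, and each strength is much larger than the one before.
In~\cite{ABC}, for instance, wave $j$ reaches the strength
$\lambda_j^{1/4+o(1)}$ in a time $\lambda_{j-1}^{-1/8+o(1)}$, where
$\log\lambda_j/\log\lambda_{j-1}\to\infty$. A rate close to Type~I
requires the coupling to keep pace with the strength.

We achieve this with three waves at each stage. Normalize the remaining
time to one, and suppose that $M$ is close to a planar flow $M^R$
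containing a shear of strength $R\gg1$ and coupling of order one. The
first wave is amplified by a factor $e^{c\sqrt R}$ and ends with
strength $N$, a large power of $R$. The second is nearly parallel to
the first, with the opposite sign and a quarter of the strength. It is
tilted slightly, so that the first shear swings its wave vector through
an angle of order one during the last $1/N$ of the interval. The third
wave has the same sign as the first, and the motion of the second turns
it at a rate comparable to $N$. On the last $1/N$ of the interval the
three waves together form a rescaled and rotated copy of $M^{R_+}$,
where $R_+$ can be prescribed. All losses are powers of $R$, and $R$
grows so slowly from stage to stage that they are subpolynomial in the
remaining time.

\subsection{Correcting the waves}

Localized waves are only approximate solutions. As in
\cite{OpenAI,ABC}, we correct them by prescribing particle
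displacements at both ends of the time interval. This problem is
coercive under an upper bound on the pressure Hessian, and a wave
lowers that Hessian when $\nu>0$. Our second wave has a negative
coupling for most of its life. Its unfavorable Hessian is almost
canceled by that of the first wave, to which it is nearly parallel.
What remains is large in supremum norm but has a small integral against
the remaining time, and this suffices for coercivity.

We carry out the whole correction on the flow map, for which the Euler
equations are polynomial. Section~\ref{sec:waves} treats the waves,
Section~\ref{sec:endpoint} solves the endpoint problem, and
Section~\ref{sec:step} adds one wave to an exact solution.
Section~\ref{sec:tower} iterates, and Section~\ref{sec:limit} takes the
limit.

\subsection*{Conventions}
The construction takes place on $I=[-1,0]$, with singular time $0$. We
write $(\nabla U)_{ij}=\partial_jU_i$, $a\otimes b=ab^T$ and
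$\hat v=v/|v|$. Matrices carry the operator norm and are compared as
quadratic forms. The Leray projection $\PP$ acts as the identity on
constants. Constants and exponents $c,C$, and the constants in
$\lesssim$ and $O(\cdot)$, are absolute unless stated otherwise and may
change from line to line.

\subsection{Choice of parameters}\label{sec:parameters}

Let $K$, $C_1$ and $C_0$ be the constants of Lemma~\ref{lem:amplify}
and Propositions~\ref{prop:return} and~\ref{prop:step}. Two further
large absolute constants $K_1,K_2$ are fixed in
Section~\ref{sec:tower}. For large $\Theta$ and $n,j\ge1$ put
\begin{equation}\label{eq:schedule}
 \begin{gathered}
 T=\Theta^{-K_2},\qquad \lambda_0=e^\Theta,\qquad
 \lambda_n=\lambda_{n-1}^{\,n+C_0^2},\qquad D_n=\lambda_{n-1}^{C_0},\\
 R_j=(\log\lambda_{3j+3})^3,\qquad \delta_j=R_j^{-K_1},\qquad
 N_j=\delta_j^{-C_1},\qquad \tau_1=1,\qquad \tau_{j+1}=\tau_j/N_j .
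 \end{gathered}
\end{equation}
Wave $n$ has frequency $\lambda_n$. Stage $j$ adds the waves $3j+1$,
$3j+2$ and $3j+3$ on $[-\tau_j,0]$.

\begin{lemma}\label{lem:parameters}
If $\Theta$ is large, then $R_j\le R_{j+1}\le R_j^2$ and
$N_j\ge4^{j+3}$. The ratio $\log(N_j/\tau_j)/\log\lambda_{3j}$ tends to
zero as $\Theta+j\to\infty$. For fixed $\Theta$ and large $j$,
\begin{equation}\label{eq:logs}
 \log N_j\le Cj\log j,\qquad \log(1/\tau_j)\ge cj^2\log j .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:parameters}.

\subsection{Provenance}

The cascade is due to~\cite{CMZZ,CMZ}. From~\cite{OpenAI,ABC} we take
the amplification of a wave by a turning shear, the endpoint problem
under a one-sided Hessian bound, and the profile with one steep slope.
Related Hessian bounds appear in the work of Brenier~\cite{Brenier}.
Gevrey norms and exact solutions at each step are used
in~\cite{OpenAI,SWZ}, and \cite{SWZ} works with exact flow maps. The
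splitting into mean and oscillatory parts follows~\cite{Cheverry,ABC}.
The wave equations are those of~\cite{CC,FV,LH}. The instability is
Rayleigh's centrifugal one~\cite{Rayleigh}, and the swinging of a wave
by a shear is Orr's mechanism~\cite{Orr}. The new ingredients are the
model $M^R$, its reproduction by three waves
(Proposition~\ref{prop:return}), and the cancellation between their
Hessians. The proof uses no theorem from the cascade papers.

\subsection{AI statement}
This paper was written by Claude, an AI model. It has not been refereed
or formally verified.

\section{Waves, their amplification and their return}\label{sec:waves}

\subsection{Waves over a background}

A \emph{background} is a $C^1$ path $M(t)$ of trace-free matrices for
which $H=-(M'+M^2)$ is symmetric. We call $H$ its \emph{Hessian}. Its
\emph{vorticity} $\omega$ is defined by $(M-M^T)v=\omega\times v$. For
trace-free $M$ one has
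\begin{equation}\label{eq:cross}
 (Mv)\times w+v\times(Mw)=-M^T(v\times w).
\end{equation}
With this identity, the symmetry of $H$ gives $\omega'=M\omega$. A
covector $q$ is \emph{transported} if $q'=-M^Tq$. Then $q\cdot\omega$
is constant, and so is the determinant of three transported covectors.

A \emph{wave} over $M$ is a pair of nonzero vectors with
\begin{equation}\label{eq:wave}
 k'=-M^Tk,\qquad a'=\cA a,\qquad k\cdot a=0,\qquad
 \cA=-(\Id-2\hat k\otimes\hat k)M .
\end{equation}
The product $k\cdot v$ is constant for every solution of $v'=\cA v$.
We write
\[
 b=k\times a,\qquad \sigma=|b|,\qquad \nu=\hat k\cdot M\hat a,\qquad
 \pw=2\nu|a|/|k| ,
\]
so that $a'=-Ma+\pw k$ and $a=b\times k/|k|^2$.

\begin{lemma}\label{lem:identities}
Let $(k,a)$ be a wave over $M$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $b'=Mb+(k\cdot\omega)a$. In particular
$(\log\sigma)'=\hat b\cdot M\hat b$.
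\item For every $v\in\R^3$, \
$b'\cdot v-b\cdot Mv=(\omega\cdot a)(k\cdot v)$.
\item $M+a\otimes k$ is a background with vorticity $\omega+b$ and
Hessian $H-2\sigma\nu\,\hat k\otimes\hat k$. If $q$ is transported by
$M$ and $\zeta'=q\cdot a$, then $q-\zeta k$ is transported by
$M+a\otimes k$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:cross} for $M^T$,
$b'=-(M^Tk)\times a-k\times Ma=Mb-k\times(\omega\times a)$, which
gives (i). The left side of (ii) is therefore
$\omega\cdot(b\times v)+(k\cdot\omega)(a\cdot v)$, and
$b\times v=(k\cdot v)a-(a\cdot v)k$. For (iii), the matrix
$G=a\otimes k$ satisfies $G^2=0$ and $G'+MG+GM=\pw\,k\otimes k$. The
last assertion follows by differentiation.
\end{proof}

We say that a wave on an interval of length at most one has
\emph{size} $P\ge2$ if
\[
 |M|\le P,\qquad P^{-1}\le|k|\le P,\qquad |a|\le P,\qquad
 |a(s)|\le P|a(t)|\quad(s\le t),
\]
and the propagator of $v'=Mv$ between any two times has norm at most
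$P$. The amplitude may grow by a factor far beyond any power of $P$.
Nevertheless, perturbations cost only powers of $P$.

\begin{lemma}\label{lem:stable}
Let $(k,a)$ be a wave of size $P$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $|\tilde\cA-\cA|\le P^{-C}$, then the propagator of
$v'=\tilde\cA v$ from $s$ to $t\ge s$ has norm at most
$P^C|a(t)|/|a(s)|$.
\item Let $\tilde M$ be a background with
$|\tilde M-M|\le\eta\le P^{-C}$. The propagators of $M$ and $\tilde M$
differ by at most $P^C\eta$. The wave over $\tilde M$ with the same
initial value satisfies $|\tilde k-k|\le P^C\eta$ and
$|\tilde a-a|\le P^C\eta|a|$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $v'=\cA v$ with $|v(s)|=1$. Then $|k\cdot v|\le P$, and
Lemma~\ref{lem:identities}(ii) gives
$(b\cdot v)'=(\omega\cdot a)(k\cdot v)$. Since $|a|$ and $|b|$ increase
up to a factor $P^C$, integration gives $|\hat b\cdot v|\le P^C$ after
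time $s$. Hence $v=\alpha a+v_\perp$ with $v_\perp\perp a$ and
$|v_\perp|\le P^C$. Taking the product of the equation with $a$ gives
$\alpha'|a|^2=a\cdot\cA v_\perp+a'\cdot v_\perp$. Thus
$|\alpha'|\le P^C/|a(s)|$, which proves (a) for $\tilde\cA=\cA$. The
general case follows from Duhamel's formula and Gronwall's inequality
for $|v|/|a|$.

In (b), Duhamel's formula gives the bounds for the propagators and for
$\tilde k$. Hence $|\tilde\cA-\cA|\le P^C\eta$, and we apply (a) to
$(\tilde a-a)'=\tilde\cA(\tilde a-a)+(\tilde\cA-\cA)a$.
\end{proof}

\subsection{The planar model}

For $k\perp e_3$ put $k^\perp=e_3\times k$ and
$S(k)=k^\perp\otimes k/|k|^2$. Call $M$ \emph{planar} if
$Me_3=M^Te_3=0$. Over a planar background, a transported covector
$k\perp e_3$ and a constant $b=ce_3$ solve the equation in
Lemma~\ref{lem:identities}(i). They define a wave with
$a\otimes k=cS(k)$.

In the rest of this section $\mu=1/4$, and $x$ denotes a scalar. For
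$t\in I$ and $R\ge1$ put $x=1-t\in[1,2]$ and
\begin{equation}\label{eq:model}
 \begin{gathered}
 \sk_1=e_1,\qquad \sk_2=xe_1+e_2,\qquad
 \sk_3=e_1-\mu(\arccot x)\,\sk_2,\\
 M^R=S(\sk_1)-\mu S(\sk_2)+RS(\sk_3).
 \end{gathered}
\end{equation}
By Lemma~\ref{lem:identities}(iii), each $\sk_i$ is transported by the
sum of the preceding terms of $M^R$. Indeed, the amplitude
$-\mu\sk_2^\perp/|\sk_2|^2$ of the second term has first component
$\mu/(1+x^2)=(\mu\arccot x)'$. So $M^R$ is a planar background, built
from zero by three waves, and its vorticity is $(R+1-\mu)e_3$. The
three couplings are
\begin{equation}\label{eq:model-couplings}
 0,\qquad \frac1{1+x^2},\qquad
 \nu^\circ=\frac1{|\sk_3|^2}\Bigl(\frac\mu{1+x^2}-\mu^2\arccot^2x\Bigr).
\end{equation}
For all $x\ge1$, the bound $\arccot x\le1/x$ gives
\begin{equation}\label{eq:positive}
 \frac\mu{1+x^2}-\mu^2\arccot^2x\ge\frac1{8(1+x^2)} .
\end{equation}
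Also $3/4\le|\sk_3|\le2$, so $c\le\nu^\circ\le C$. By
Lemma~\ref{lem:identities}(iii), the three waves have size $CR^C$ and
the propagator of $M^R$ is at most $CR^C$.

\subsection{Amplification}

We call a wave on $I$ of size $P$ \emph{regular} if $|k(0)|=|a(0)|=1$
and there is a transported covector $q_0$ such that
\begin{equation}\label{eq:regular}
 \nu\ge P^{-1},\qquad k\cdot\omega\ge P^{-1},\qquad |q_0|\le P,\qquad
 q_0\cdot a\ge|a|/P,\qquad q_0\cdot b>0 .
\end{equation}

\begin{lemma}\label{lem:amplify}
There is an absolute constant $K$ such that, for large $R$, every
background on $I$ with $|M-M^R|\le R^{-K}$ carries a regular wave of
size $P=R^C$ with $|a(t)|\le Pe^{-c\sqrt R|t|}$.
\end{lemma}
\begin{proof}
First take $M=M^R$. Put $\Omega=R+1-\mu$ and $k=\sk_3+e_3$. This
covector is transported, and $k\cdot\omega=\Omega$. For an amplitude
$a\perp k$ let
\[
 z=e_3\cdot b=\sk_3^\perp\cdot a=-\sk_3\cdot b .
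\]
Lemma~\ref{lem:identities}(i) gives
$z'=\Omega\,e_3\cdot a=-\Omega\,\sk_3\cdot a$, and \eqref{eq:wave}
gives $(e_3\cdot a)'=\pw$. The number $d=\hat\sk_3\cdot M\hat\sk_3$ is
$O(1)$, because $S(\sk_3)$ does not contribute to it. Expanding the
planar part of $a$ along $\sk_3$ and $\sk_3^\perp$, we obtain
\begin{equation}\label{eq:z}
 k\cdot Ma=\nu^\circ z-\frac d\Omega z',\qquad
 |k|^2z''=2\Omega\nu^\circ z-2dz' .
\end{equation}
Choose $a(-1)$ so that $z(-1)=1$ and $z'(-1)=\sqrt R$. The quotient
$Y=z'/z$ satisfies
\[
 |k|^2(Y'+Y^2)=2\Omega\nu^\circ-2dY .
\]
For large $R$, the derivative $Y'$ is positive at $Y=c\sqrt R$ and
negative at $Y=C\sqrt R$. Hence $c\sqrt R\le Y\le C\sqrt R$ on $I$.
Consequently $z$ is positive, it grows at least at the rate
$c\sqrt R$, and $|a|$ is comparable to $z$. By \eqref{eq:z},
$\nu\ge c$. For $q_0=-\sk_3$ we have $q_0\cdot b=z$ and
$q_0\cdot a=Yz/\Omega\ge cR^{-1/2}z$.

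After multiplication of $a$ by a positive constant, this wave has size
$R^C$. If $K$ is large, Lemma~\ref{lem:stable}(b) shows that the lower
bounds for $\nu$, $k\cdot\omega$, $q_0\cdot\hat a$ and
$q_0\cdot\hat b$, and the growth of $|a|$, persist over $M$ up to
factors of two. Finally we normalize $k(0)$ and $a(0)$.
\end{proof}

\subsection{Return to the model}

The following proposition is the main new step. An index $i$ on
$b,\sigma,\nu$ refers to wave $i$, and on $H,\omega$ to the background
$M_i$.

\begin{proposition}\label{prop:return}
There is an absolute constant $C_1$ with the following property. Let
$(k,a)$ be a regular wave of size $P\ge C_1$ over $M_0=M$, and let
\[
 0<\delta\le P^{-C_1},\qquad N=\delta^{-C_1},\qquad 1\le R\le\delta^{-1}.
\]
Then there are waves $(k_i,a_i)$ over $M_{i-1}$, $i=1,2,3$, where
$M_i=M_{i-1}+a_i\otimes k_i$ and $(k_1,a_1)=(k,Na)$, such that the
following hold on $I$.
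\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Each wave has size $N^C$, and $|a_i|\le N^C|a|$.
\item $H_i-H\le h_*(t)\Id$ for $i=1,2,3$, where $h_*\ge0$ and
$\int_I|t|h_*\dd t\le N^{-1/2}$.
\item $|\omega_3|\ge N^{-C}$.
\item For a constant rotation $Q$, \
$|N^{-1}Q^TM_3(t/N)Q-M^R(t)|\le CRP\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(E_1,E_2,E_3)=(\hat k,\hat a,\hat b)$, and put
\[
 x=1+N|t|,\qquad \varepsilon=P\delta .
\]
We call $[-1,-\delta]$ the \emph{early} range and $[-\delta,0]$ the
\emph{late} range. The symbol $\cO$ stands for any quantity bounded by
$\delta^{-C}/N$. The constants $C$ in the proof do not depend on $C_1$.
For large $C_1$ we therefore have $|\cO|\le N^{-1/2}$ and
$N^{-1/2}\log N\le\varepsilon$, while $P^2\varepsilon$ and
$\varepsilon\log N$ are small.

\smallskip\noindent\emph{1. The second wave vector.}
Let $q_1$ be the transported covector with $q_1(0)=a(0)$, and set
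\[
 q=q_1+\delta q_0,\qquad f(t)=1+N\int_t^0q\cdot a\dd s,\qquad k_2=fk+q .
\]
By Lemma~\ref{lem:identities}(iii), $k_2$ is transported by $M_1$. We
need to know that $f$ does not approach zero at an earlier time. The
functions $z_l=q_l\cdot b$ satisfy $z_l'=(k\cdot\omega)\,q_l\cdot a$.
Since $a\times b=|a|^2k$,
\[
 (z_1/z_0)'=(k\cdot\omega)\det(q_1,q_0,k)\,|a|^2/z_0^2 .
\]
The determinant is constant and equals $z_0(0)>0$. As $z_1(0)=0$, it
follows that $z_1\le0$, that is, $\int_t^0q_1\cdot a\ge0$. Moreover
$|a(t)|\ge e^{-P|t|}$, so \eqref{eq:regular} gives
$\int_t^0q_0\cdot a\ge|t|/(2P^2)$. Hence
\begin{equation}\label{eq:k2-early}
 \delta^3N\le f\le N/\delta,\qquad k_2=f(k+\cO)\qquad\text{(early)}.
\end{equation}
In the late range $k$, $a$ and $q_1$ are within $O(\varepsilon)$ of
their final values, so
\begin{equation}\label{eq:k2-late}
 |k|,\,|a|=1+O(\varepsilon),\qquad q=E_2+O(\varepsilon),\qquad
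 f=(1+O(\varepsilon))x\qquad\text{(late)}.
\end{equation}
It follows that $k_l=k_2$ has these properties for $s\le t$:
\begin{equation}\label{eq:angles}
 \begin{aligned}
 &\hat k_l=E_1+\cO,&&|k_l(t)|\le\delta^{-C}|k_l(s)|&&\text{(early)},\\
 &|\hat k_l-E_1|\lesssim x^{-1},\quad|\hat k_l\cdot E_3|\lesssim\varepsilon x^{-1},
 &&|k_l(t)|\lesssim|k_l(s)|&&\text{(late)}.
 \end{aligned}
\end{equation}

\smallskip\noindent\emph{2. The vorticity of a nearly parallel wave.}
Put $c_2=-\mu$ and $c_3=R$. Let $i\in\{2,3\}$, suppose that
\eqref{eq:angles} holds for $2\le l\le i$, and start wave $i$ from
$a_i=c_iN\,b\times k_i/|k_i|^2$ at $t=-1$. We claim that
\begin{equation}\label{eq:parallel}
 \frac{b_i}{c_iN\sigma}=E_3+\cO\quad\text{(early)},\qquad
 \frac{b_i}{c_iN\sigma}=E_3+O(\varepsilon)\quad\text{(late)}.
\end{equation}
We treat $i=2$ first, and then $i=3$. With maxima over $l\le i$, put
\[
 \theta=\max|\hat k_l-E_1|,\qquad \vartheta=\max|\hat k_l\cdot E_3|,\qquad
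 \psi_l=|\hat a_l\cdot E_3|,\qquad \beta=\vartheta+\max\psi_l .
\]
Note that $\psi_1=0$, and that $\hat b_i$ is within $C\beta$ of one of
$\pm E_3$. We work on the largest interval starting at $-1$ on which
$\sigma_i/(|c_i|N\sigma)\in[\frac12,2]$.

For $l<i$ we have $\sigma_l\lesssim N\sigma$, and both
$\hat k_i\cdot\hat a_l$ and $\hat k_l\cdot\hat a_i$ are $O(\theta)$.
Thus
\begin{equation}\label{eq:nu-i}
 |\nu_i-\hat k_i\cdot M\hat a_i|\lesssim N\sigma\theta^2 .
\end{equation}
By Lemma~\ref{lem:identities}(ii) and the equation for $a_i$,
\[
 (b\cdot a_i)'=(\omega\cdot a)(k\cdot a_i)+2\nu_i|a_i|\,b\cdot\hat k_i
 -\sum_{l<i}(b\cdot a_l)(k_l\cdot a_i).
\]
Therefore
\begin{equation}\label{eq:pairing}
 |(b\cdot a_i)'|\lesssim\sigma|a_i|
 \bigl(P\theta+N\sigma\theta^2\vartheta+N\sigma\theta\psi_{i-1}\bigr),
 \qquad |b\cdot a_i|=\sigma|a_i|\psi_i .
\end{equation}
Next, $\hat b_i\cdot\hat a_l=O(\beta)$ and
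$\hat b_i\cdot\hat k_l=\hat b_i\cdot(\hat k_l-\hat k_i)=O(\vartheta+\theta\beta)$.
So Lemma~\ref{lem:identities}(i) gives
\begin{equation}\label{eq:strength}
 |(\log(\sigma_i/\sigma))'|\lesssim P\beta+N\sigma\beta(\vartheta+\theta\beta).
\end{equation}

At $t=-1$ we have $b\cdot a_i=0$, and \eqref{eq:parallel} holds. In the
early range the parenthesis in \eqref{eq:pairing} is $\cO$, because
$N\cO^2=\cO$. The weight $\sigma|a_i|$ is comparable to
$|c_i|N\sigma^2/|k_i|$, so it increases up to a factor $\delta^{-C}$.
Hence $\psi_i=\cO$, and the right side of \eqref{eq:strength} is $\cO$
as well.

In the late range the weight increases up to an absolute factor, and
\[
 \int_{-\delta}^t\frac{\dd s}x\lesssim\frac{\log N}N,\qquad
 \int_{-\delta}^t\frac{N\dd s}{x^3}\le\frac1{x(t)^2}.
\]
Integrating \eqref{eq:pairing} for $i=2$, and then for $i=3$, gives
\[
 \psi_2\lesssim N^{-1/2}+\varepsilon x^{-2},\qquad
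 \psi_3\lesssim N^{-1/2}\log N+\varepsilon x^{-2}.
\]
Thus $\beta\lesssim\varepsilon$, and the integral of the right side of
\eqref{eq:strength} is
$O(P\delta\varepsilon+\varepsilon^2\log N)=O(\varepsilon)$. In both
ranges $\sigma_i/(|c_i|N\sigma)$ stays close to one, so the interval is
all of $I$. The sign in \eqref{eq:parallel} is fixed by continuity.

\smallskip\noindent\emph{3. The third wave vector.}
Since $k$ is transported by $M_1$, the covector
\[
 k_3=k-\zeta k_2,\qquad
 \zeta'=k\cdot a_2=-\frac{b_2\cdot(k\times q)}{|k_2|^2},\qquad
 \zeta(-1)=\frac\mu{f(-1)},
\]
is transported by $M_2$. Note that $b\cdot(k\times q)=|k|^2q\cdot a$.
In the early range \eqref{eq:k2-early} and \eqref{eq:parallel} give
$\zeta'=\mu N(q\cdot a)/f^2+\cO/N=(\mu/f)'+\cO/N$. Hence
\begin{equation}\label{eq:k3-early}
 \zeta f=\mu+\cO,\qquad k_3=(1-\mu)k+\cO\qquad\text{(early)}.
\end{equation}
At $t=-\delta$ we have $x\ge N\delta$, so
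$\zeta=(1+O(\varepsilon))\mu\arccot x$ there. By \eqref{eq:k2-late} and
\eqref{eq:parallel},
\begin{equation}\label{eq:k3-late}
 \zeta'=(1+O(\varepsilon))\frac{\mu N}{1+x^2},\qquad
 \zeta=(1+O(\varepsilon))\mu\arccot x\qquad\text{(late)}.
\end{equation}
Since $k_3=(1-\zeta f)k-\zeta q$ and $\mu x\arccot x\le\frac14$, the
covector $k_3$ satisfies \eqref{eq:angles}, and $|k_3|$ is comparable
to $|k|$. So \eqref{eq:parallel} holds for $i=3$.

\smallskip\noindent\emph{4. The signs of the couplings.}
We have $\hat a_i=\hat b_i\times\hat k_i$. In the early range
\eqref{eq:nu-i} and \eqref{eq:parallel} therefore give $\nu_2=-\nu+\cO$
and $\nu_3=\nu+\cO$. In the late range they give
\[
 |\hat k_2\cdot M\hat a_2+\nu|+|\hat k_3\cdot M\hat a_3-\nu|
 \le CP(x^{-1}+\varepsilon)\le\tfrac14\nu+CP^3x^{-2},
\]
where we used $\nu\ge1/P$. The remaining parts of the couplings can be
computed exactly. Since $k_3\cdot a=-\zeta\,q\cdot a$,
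$k_3\cdot a_2=\zeta'$ and $k\cdot a_3=\zeta\,k_2\cdot a_3$,
\begin{align*}
 \hat k_2\cdot(M_1-M)\hat a_2&=N(q\cdot a)\zeta'/\sigma_2,\\
 \hat k_3\cdot(M_2-M)\hat a_3
 &=\frac{\hat b_3\cdot(k\times q)}{|k_3|^2}\bigl(\zeta'-N\zeta^2q\cdot a\bigr).
\end{align*}
By \eqref{eq:k2-late}, \eqref{eq:k3-late} and \eqref{eq:positive},
both are at least $cNx^{-2}$ in the late range. This exceeds
$CP^3x^{-2}$. Hence, on all of $I$,
\[
 \nu_2\ge-\tfrac54\nu,\qquad \nu_3>0 .
\]
The first and third waves thus lower the Hessian. For the second we use
$\frac52\sigma_2\le N\sigma$ and
$(\hat k_2\cdot v)^2\le2(E_1\cdot v)^2+2|\hat k_2-E_1|^2|v|^2$ to obtain
\[
 H_2-H\le N\sigma\nu\bigl(-2E_1\otimes E_1+\hat k_2\otimes\hat k_2\bigr)
 \le2N\sigma\nu|\hat k_2-E_1|^2\Id=:h_*\Id .
\]
Here $h_*=\cO$ in the early range and $h_*\lesssim PNx^{-2}$ in the
late range. Therefore $\int_I|t|h_*\le\cO+CPN^{-1}\log N$, which
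proves (b).

\smallskip\noindent\emph{5. The remaining assertions.}
The lengths $|k_i|$ lie between $N^{-1}$ and $N^2$. With
\eqref{eq:parallel}, and Lemma~\ref{lem:identities}(iii) for the
propagators, this gives (a).

The product $k_3\cdot\omega_3=k_3\cdot(\omega+Nb+b_2)$ is constant. At
$t=-1$ we have $Nk_3\cdot b=-\mu N(q\cdot b)/f$ and
$k_3\cdot b_2=-(q\cdot b_2)/f=\mu N(q\cdot b)/f+\cO$. These terms
cancel, and \eqref{eq:k3-early} leaves
$(1-\mu)k\cdot\omega+\cO\ge1/(2P)$. This proves (c).

Finally let $Qe_l=E_l(0)$. For $t\in I$, \eqref{eq:k2-late},
\eqref{eq:parallel} and \eqref{eq:k3-late} give
$Q^Tk_i(t/N)=\sk_i(t)+O(\varepsilon)$ and
$Q^Tb_i(t/N)=c_iN(e_3+O(\varepsilon))$, with $c_1=1$. Since
$a_i\otimes k_i=(b_i\times k_i)\otimes k_i/|k_i|^2$ and
$|M|/N\le\varepsilon$, this proves (d).
\end{proof}

\section{The endpoint problem}\label{sec:endpoint}

An \emph{Euler flow} is a map $X(t,y)$ on $I\times\T$, twice
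continuously differentiable in $t$ and smooth in the label $y$, such
that $X-y$ is periodic and $F=\nabla X$ satisfies
\begin{equation}\label{eq:lagrange}
 \PP(F^TX_{tt})=0,\qquad \det F=1 .
\end{equation}
We do not require $X$ to be the identity at any time. Each $X(t,\cdot)$
is a local diffeomorphism homotopic to the identity, hence a
diffeomorphism. So $U=X_t\circ X^{-1}$ is a smooth solution of
\eqref{eq:euler} with a periodic pressure $p$, and
\[
 M=F_tF^{-1}=(\nabla U)\circ X,\qquad H=-F_{tt}F^{-1}=(D^2p)\circ X .
\]
For each label, $M(\cdot,y)$ is a background with Hessian $H(\cdot,y)$.

For functions of $(t,y)$, or of $(t,y,s)$ with a phase
$s\in\R/\mathbb Z$, we use the Gevrey norms
\begin{equation}\label{eq:gevrey}
 \norm f_\rho=\sum_\beta\frac{\rho^{|\beta|}}{\beta!^2}
 \sup_t\norm{\partial^\beta f(t)}_{H^3},\qquad
 \norm f_{\rho,2}=\norm f_\rho+\norm{f_t}_\rho+\norm{f_{tt}}_\rho ,
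\end{equation}
where $\partial^\beta$ acts on $(y,s)$. Their properties are collected
in Appendix~\ref{app:gevrey}.

We call a matrix field $F$ \emph{$D$-admissible}, with $D\ge2$, if
$\norm F_{1/D,2}\le D$, $|F^{-1}|\le D$ and
\begin{equation}\label{eq:coercive}
 -F_{tt}F^{-1}\le h(t)\Id\quad\text{for some $h\ge0$ with}\quad
 \int_I|t|h\dd t\le\tfrac34 .
\end{equation}
The linearization of the first equation in \eqref{eq:lagrange} is
$\PP\cL$, where
\[
 \cL\xi=F^T\xi_{tt}-F_{tt}^T\xi .
\]
Indeed, if $F=\nabla Y$, then
\begin{equation}\label{eq:expand}
 (F+\nabla\xi)^T(Y+\xi)_{tt}
 =F^TY_{tt}+\cL\xi+(\nabla\xi)^T\xi_{tt}+\nabla(\xi\cdot Y_{tt}).
\end{equation}

\begin{lemma}\label{lem:inverse}
Let $F$ be $D$-admissible. There is a linear map $(f,G)\mapsto z$,
defined for divergence-free $f$ and for $G$ of zero spatial mean, such
that $\PP\cL(Fz)=f$ and $\diver z=G$. For all $\rho\le D^{-C}$,
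\[
 \norm z_{\rho,2}\le D^C(\norm f_\rho+\norm G_{\rho,2}),\qquad
 \norm{\nabla z}_{\rho,2}\le D^C(\norm f_\rho+\norm{\nabla f}_\rho+\norm G_{\rho,2}).
\]
\end{lemma}
\begin{proof}
Subtracting $\nabla\Delta^{-1}G$ from $z$ reduces the problem to $G=0$.
We then impose $z(-1)=z(0)=0$. Let $L^2_\sigma$ be the space of
divergence-free fields in $L^2(\T)$. For
$z,\tilde z\in H^1_0(I;L^2_\sigma)$ put $\xi=Fz$ and
$\tilde\xi=F\tilde z$. The weak form of the equation is
\[
 \iint\bigl(\xi_t\cdot\tilde\xi_t+\xi\cdot F_{tt}F^{-1}\tilde\xi\bigr)
 =-\iint f\cdot\tilde z .
\]
Since $|\xi(t,y)|^2\le|t|\int_I|\xi_t|^2$, condition
\eqref{eq:coercive} shows that for $\tilde z=z$ the left side is at
least $\frac14\iint|\xi_t|^2\ge D^{-C}\iint|z_t|^2$. The Lax--Milgram
theorem gives a unique solution. It satisfies
\begin{equation}\label{eq:strong}
 \PP\bigl(F^TFz_{tt}+2F^TF_tz_t+(F^TF_{tt}-F_{tt}^TF)z\bigr)=f ,
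\end{equation}
and $\PP F^TF$ has an inverse of norm at most $D^2$ on $L^2_\sigma$.
Hence $z_{tt}\in L^2_tL^2$, so $z_t\in C_tL^2$, and then
$z_{tt}\in C_tL^2$. We obtain
$\norm z_{C^2_tL^2}\le D^C\norm f_{C_tL^2}$. Lemma~\ref{lem:lifting}
gives the first bound. The second follows by applying the first to the
derivatives of \eqref{eq:strong}.
\end{proof}

\begin{lemma}\label{lem:exact}
Let $Y-y$ be periodic and $C^2$ in time, let $F=\nabla Y$ be
$D$-admissible, and suppose that
\[
 \norm{\PP(F^TY_{tt})}_{1/D}+\norm{\det F-1}_{1/D,2}\le\varepsilon\le D^{-C}.
\]
Then there is an Euler flow $Y+\xi$ with
$\norm\xi_{\rho,2}+\norm{\nabla\xi}_{\rho,2}\le D^C\varepsilon$, where
$\rho=D^{-C}$.
\end{lemma}
\begin{proof}
Write $\xi=Fz$. By the Piola identity,
\[
 \det(F+\nabla\xi)=\det F+\diver((\det F)z)+\cN',\qquad
 \cN'=\tr(F\adj\nabla\xi)+\det\nabla\xi .
\]
Both determinants have integral one, so $\cN'$ has zero mean. By
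\eqref{eq:expand} we must solve
\begin{align*}
 \PP\cL(Fz)&=-\PP(F^TY_{tt})-\PP\bigl((\nabla\xi)^T\xi_{tt}\bigr),\\
 \diver z&=1-\det F-\diver\bigl((\det F-1)z\bigr)-\cN' .
\end{align*}
Let $[z]=\norm z_{\rho,2}+\norm{\nabla z}_{\rho,2}$. The quadratic term
in the first equation loses no derivative, because
\[
 \curl\bigl((\nabla\xi)^T\xi_{tt}\bigr)=\sum_i\nabla\xi^i_{tt}\times\nabla\xi^i
 \qquad\text{and}\qquad \norm{\nabla\PP w}_\rho\lesssim\norm{\curl w}_\rho .
\]
For $[z]\le1$, the right sides are therefore at most
$D^C(\varepsilon+[z]^2)$ in the norms of Lemma~\ref{lem:inverse}, with
Lipschitz constant at most $D^C(\varepsilon+[z])$. Composed with the
inverse of that lemma, they define a contraction on a ball
$[z]\le D^C\varepsilon$.
\end{proof}

\section{From a localized wave to an exact solution}\label{sec:step}

We now add a wave to an Euler flow near the label $y=0$. Quantities
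with a tilde belong to the new flow.

\begin{proposition}\label{prop:step}
There is an absolute integer $C_0$ with the following property. Let
$D\ge C_0$, let $X$ be an Euler flow with $\norm F_{1/D,2}\le D$, and
let $(k,a)$ be a wave of size $D$ over $M(\cdot,0)$ on
$[t_0,0]\subset I$. Suppose that $h\ge0$, $\int_I|t|h\dd t\le\frac12$
and
\begin{equation}\label{eq:step-hessian}
 H\le h\Id\quad\text{on }I\times\T,\qquad
 H(\cdot,0)-2\sigma\nu\,\hat k\otimes\hat k\le h\Id\quad\text{on }[t_0,0].
\end{equation}
Let $\chi:I\to[0,1]$ be smooth with $|\chi'|\le D$, and vanishing near
$[-1,t_0]$ if $t_0>-1$. Put
\[
 \varepsilon=e^{-D}+\sup\{|a(t)|:\ t\ge t_0,\ \chi(t)<1\},
\]
where $\sup\emptyset=0$. If $\lambda\ge D^{C_0}$ and
$\varepsilon\le\lambda^{-C_0}$, then there is an Euler flow $\tilde X$
with $\norm{\tilde F}_{\lambda^{-C_0},2}\le\lambda^{C_0}$ and the
following properties.
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=*]
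\item There is a function $0\le\alpha(t,y)\le1$, equal to one for $y=0$
and $t\ge t_0$, and zero on $\mathcal U=\{t<t_0\}\cup\{|y|>1/D\}$, such
that
\[
 |\tilde M-M-\alpha\,a\otimes k|
 +|\tilde H-H+2\alpha\sigma\nu\,\hat k\otimes\hat k|\le1/D .
\]
\item $\tilde H\le(h+1/D)\Id$.
\item $|\tilde X-X|+|\tilde X_t-X_t|\le\lambda^{-1/2}$. On $\mathcal U$,
for $i\le2$ and all $m\ge0$,
\[
 |\partial_t^i\nabla^m(\tilde X-X)|
 \le C_m\bigl(D^{C(m+1)}\lambda^{-1}+\lambda^{C(m+1)}\varepsilon\bigr).
\]
\end{enumerate}
If $X$ is odd in $y$, then so is $\tilde X$.
\end{proposition}

The proof occupies this section. Its exponents $C$ do not depend on
$C_0$, which is chosen last.

\subsection{The transverse equation}

The vector $k_*=F(t,0)^Tk(t)$ is constant. Put
\[
 \kappa=F^{-T}k_*,\qquad \cA(t,y)=-(\Id-2\hat\kappa\otimes\hat\kappa)M,\qquad
 \gamma(t)=\max_{[t_0,t]}|a| ,
\]
with $\gamma=\gamma(t_0)$ before $t_0$. Then $\kappa(t,0)=k(t)$,
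$D^{-C}\le|\kappa|\le D^C$, and $\gamma/D\le|a|\le\gamma\le D$ on
$[t_0,0]$. Since $F^{-1}=\adj F$, Appendix~\ref{app:gevrey} bounds
$F^{-1}$, $\kappa$ and $|\kappa|^{-2}$ by $D^C$ in
$\norm\cdot_{\rho,2}$, and $M$, $H$ and $\cA$ by $D^C$ in
$\norm\cdot_\rho$, whenever $\rho\le D^{-C}$. In particular these
fields have Lipschitz constants $D^C$ in $y$.

Let $\ell$ be a negative power of $D$ with a sufficiently large
absolute exponent. By Lemma~\ref{lem:stable}(a), for $|y|\le\ell$ the
propagator of $\cA(\cdot,y)$ from $t'$ to $t\ge t'$ is at most
$D^C\gamma(t)/\gamma(t')$. By Lemma~\ref{lem:lifting}, solutions of
$w_t=\cA w+f$ supported in $|y|\le\ell$ satisfy
\begin{equation}\label{eq:forward}
 \norm{w/\gamma}_\rho\le D^C\bigl(\norm{w(t_0)}_\rho/\gamma(t_0)+\norm{f/\gamma}_\rho\bigr).
\end{equation}

For a function $f(t,y,s)$, write $\av f$ for its average in $s$,
$f^\circ=f-\av f$, and $\partial_s^{-1}f$ for the zero-mean primitive
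of $f^\circ$. Call $f$ \emph{oscillatory} if $\av f=0$ and $f$ vanishes
for $|y|>\ell$ and for $t<t_0$. For an oscillatory displacement $\xi$
and pressure $\pi$, put
\[
 |\xi,\pi|_\rho=\sum_{i\le2}\norm{\gamma^{-1}\partial_t^i\xi}_\rho+\norm{\gamma^{-1}\pi}_\rho .
\]

\begin{lemma}\label{lem:transverse}
For oscillatory $f$ and $G$, the system
\[
 \cL\xi+k_*\pi_s=f,\qquad \kappa\cdot\xi=G
\]
has an oscillatory solution, linear in $(f,G)$, such that
$|\xi,\pi|_\rho\le D^C(\norm{f/\gamma}_\rho+|G,0|_\rho)$ for all
$\rho\le D^{-C}$.
\end{lemma}
\begin{proof}
Subtracting $G\kappa/|\kappa|^2$ from $\xi$, we may assume $G=0$. Since
$H$ is symmetric, $w=\xi_t-M\xi$ satisfies
\begin{equation}\label{eq:factor}
 F^{-T}\cL\xi=\xi_{tt}+H\xi=w_t+Mw .
\end{equation}
With $f_1=F^{-T}f$, solve
$w_t=\cA w+(\Id-\hat\kappa\otimes\hat\kappa)f_1$ from $w(t_0)=0$. Then
$\kappa\cdot w=0$. Set
\[
 \xi=F\int_{t_0}^tF^{-1}w,\qquad
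 \pi=\partial_s^{-1}\frac{\kappa\cdot f_1-2\kappa\cdot Mw}{|\kappa|^2}.
\]
These fields solve the system. The bound follows from
\eqref{eq:forward}, \eqref{eq:factor} and the monotonicity of $\gamma$.
\end{proof}

\subsection{The leading wave}

Fix even functions $g_0$ on $\R^3$ and $g_1$ on $\R$ of Gevrey class
two, with values in $[0,1]$, equal to one at the origin and supported
in the ball of radius $1/4$. Put $g(y)=g_0(y/\ell)$. Define an odd
periodic profile by
\[
 \varphi'(s)=\frac{g_1(s/\ell)-c_\ell}{1-c_\ell}\quad(|s|\le\tfrac12),\qquad
 c_\ell=\ell\int_\R g_1 .
\]
Then $\varphi'(0)=1$ and $-\ell\le\varphi'\le1$. Both $g$ and $\varphi$
are bounded by $D^C$ in $\norm\cdot_\rho$ for $\rho\le D^{-C}$.

Let $A$ solve $A_t=\cA A$ with
$A(t_0)=g\,(\Id-\hat\kappa\otimes\hat\kappa)a(t_0)$. Then
$\kappa\cdot A=0$, and Duhamel's formula gives
\begin{equation}\label{eq:near-center}
 |A(t,y)-g(y)a(t)|\le D^C\ell ,
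\end{equation}
with an exponent that is independent of the choice of $\ell$. Put
\[
 Z=F\int_{t_0}^tF^{-1}\chi A,\qquad
 \pw_A=\frac{2\kappa\cdot MA}{|\kappa|^2},\qquad
 \xi_1=\lambda^{-1}\varphi Z,\qquad
 \pi_1=-\lambda^{-1}\chi\pw_A\,\partial_s^{-1}\varphi .
\]
By \eqref{eq:forward} and \eqref{eq:factor}, these oscillatory fields
satisfy $|\xi_1,\pi_1|_\rho\le B/\lambda$, where $B=D^C$, and
\begin{equation}\label{eq:leading}
 \cL\xi_1+k_*\partial_s\pi_1=f_\chi:=\lambda^{-1}\chi'\varphi F^TA,\qquad
 \kappa\cdot\xi_1=0,\qquad \norm{f_\chi}_\rho\le D^C\varepsilon .
\end{equation}

\subsection{The finite expansion}

We look for an approximate flow $Y=X+\xi^\natural$, where
$\xi^\natural(t,y)=\xi(t,y,\lambda k_*\cdot y)$ on the unit cell. Here
$\xi=\xi^\circ+\bar\xi$ with $\xi^\circ$ oscillatory and
$\bar\xi=\av\xi$. The field $\xi^\natural$ is periodic, since
$\xi^\circ$ vanishes near the boundary of the cell. Its gradient is
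$(\tilde\nabla\xi)^\natural$, where
$\tilde\nabla=\nabla+\lambda k_*\partial_s$.

The quadratic term of \eqref{eq:expand} is
$(\tilde\nabla\xi)^T\xi_{tt}=\mathcal Q(\xi)+\tilde\nabla\partial_s^{-1}(\xi_s\cdot\xi_{tt})$,
where
\[
 \mathcal Q(\xi)=(\nabla\xi)^T\xi_{tt}-\nabla\partial_s^{-1}(\xi_s\cdot\xi_{tt})
 +\lambda k_*\av{\xi_s\cdot\xi_{tt}} .
\]
The fast derivative enters the determinant through a matrix of rank
one. With $J=F^{-1}\nabla\xi$ we therefore have
\begin{gather*}
 \det(F+\tilde\nabla\xi)=1+\lambda\kappa\cdot\xi_s+\diver(F^{-1}\xi)+\cN(\xi),\\
 \cN(\xi)=\bigl(\det(\Id+J)-1-\tr J\bigr)
 +\lambda k_*\cdot\bigl(\adj(\Id+J)-\Id\bigr)F^{-1}\xi_s .
\end{gather*}
The operators $\tilde\nabla_i$ commute and have constant coefficients,
so this determinant has integral one in $(y,s)$. Hence $\av{\cN(\xi)}$
has zero spatial mean.

Consequently $Y$ would solve \eqref{eq:lagrange}, up to the error
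$\PP f_\chi^\natural$, if $W=(\xi^\circ,\pi,\bar\xi)$ satisfied
\begin{equation}\label{eq:system}
 \begin{aligned}
 \cL\xi^\circ+k_*\pi_s&=f_\chi-\lambda^{-1}\nabla\pi-\mathcal Q(\xi)^\circ,
 &\kappa\cdot\xi^\circ&=-\lambda^{-1}\partial_s^{-1}\bigl(\diver(F^{-1}\xi)+\cN(\xi)\bigr),\\
 \PP\cL\bar\xi&=-\PP\av{\mathcal Q(\xi)},
 &\diver(F^{-1}\bar\xi)&=-\av{\cN(\xi)} .
 \end{aligned}
\end{equation}
Given $W$, insert it into the right sides, omit $f_\chi$, solve the two
lines by Lemmas~\ref{lem:transverse} and~\ref{lem:inverse}, and add
$(\xi_1,\pi_1,0)$. Call the result $\Psi(W)$. Lemma~\ref{lem:inverse}
applies because $F$ is $D^C$-admissible by \eqref{eq:step-hessian}.

The map $\Psi$ loses derivatives, so we iterate it only
$n=\lfloor D\rfloor$ times. At each step we decrease the radius by
$\rho/(2n+4)$, starting from $\rho=D^{-C}$. By Lemma~\ref{lem:calculus}
the derivatives in one step cost a factor $D^C$.

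Consider two triples in the set
\begin{equation}\label{eq:ball}
 |\xi^\circ,\pi|\le2B\lambda^{-1},\qquad \norm{\bar\xi}_{\cdot,2}\le\lambda^{-3/4}.
\end{equation}
Let $d^\circ$ and $\bar d$ be the norms of the oscillatory and mean
parts of their difference. We use the following facts about
\eqref{eq:system}.
\begin{itemize}[leftmargin=*]
\item In the first line, apart from $f_\chi$, the linear terms are
$\lambda^{-1}$ times an oscillatory field. The nonlinear terms carry no
positive power of $\lambda$. Each has an oscillatory factor, which
supplies the support condition and the weight $\gamma$.
\item In the second line all terms are nonlinear. Those with the factor
$\lambda$ contain $\xi_s=\xi_s^\circ$. They have zero average unless
they contain a second oscillatory factor.
\end{itemize}
Since $\gamma\le D$, the images under $\Psi$ differ, at the smaller
radius, by
\[
 d^\circ_{\rm new}\le D^C(\lambda^{-3/4}d^\circ+\lambda^{-1}\bar d),\qquad
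 \bar d_{\rm new}\le D^C(d^\circ+\lambda^{-3/4}\bar d).
\]
So $\Psi$ multiplies the distance $d^\circ+\lambda^{-1/2}\bar d$ by at
most $D^C\lambda^{-1/2}\le\lambda^{-1/3}$.

Start from $W_0=0$ and put $W_{i+1}=\Psi(W_i)$. Then
$W_1=(\xi_1,\pi_1,0)$ is at distance at most $B/\lambda$ from $W_0$.
By induction the later iterates remain within $D^C\lambda^{-3/2}$ of
$W_1$, and hence in \eqref{eq:ball}. For $W=W_n$ we obtain, at radius
$\rho/2$,
\begin{equation}\label{eq:iterate}
 |\xi^\circ-\xi_1,\pi-\pi_1|\le D^C\lambda^{-3/2},\qquad
 \norm{\bar\xi}_{\rho/2,2}\le D^C\lambda^{-1}.
\end{equation}
The error in \eqref{eq:system} is the difference of the right sides at
$W_n$ and at $W_{n-1}$. It is at most
$\lambda^{C-n/3}\le\lambda^Ce^{-D}$. With \eqref{eq:expand},
\eqref{eq:leading} and Lemma~\ref{lem:calculus}, the map
$Y=X+\xi^\natural$ therefore satisfies, for $\rho'=\lambda^{-C}$,
\begin{equation}\label{eq:residual}
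 \norm{\nabla Y}_{\rho',2}\le\lambda^C,\qquad
 \norm{\PP((\nabla Y)^TY_{tt})}_{\rho'}+\norm{\det\nabla Y-1}_{\rho',2}
 \le\lambda^C\varepsilon .
\end{equation}

\subsection{The exact solution}

By \eqref{eq:iterate}, $\nabla Y$ and its first two time derivatives
are uniformly within $D^C\lambda^{-1/2}$ of those of
\[
 F^\flat=(\Id+\varphi'Z\otimes\kappa)F,\qquad \varphi'=\varphi'(\lambda k_*\cdot y).
\]
Since $\kappa\cdot Z=0$, the first factor has inverse
$\Id-\varphi'Z\otimes\kappa$, and $(F^\flat)^{-T}k_*=\kappa$. From
$Z_t-MZ=\chi A$ and \eqref{eq:factor} we find
\begin{equation}\label{eq:flat}
 F^\flat_t(F^\flat)^{-1}=M+\varphi'\chi A\otimes\kappa,\qquad
 -F^\flat_{tt}(F^\flat)^{-1}=H-\varphi'(\chi\pw_A\kappa+\chi'A)\otimes\kappa .
\end{equation}
Put $\alpha=g\max\{\varphi',0\}$ for $t\ge t_0$, and $\alpha=0$ before.
By \eqref{eq:near-center}, $\varphi'\ge-\ell$ and the definition of
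$\varepsilon$, the right sides of \eqref{eq:flat} equal
\[
 M+\alpha\,a\otimes k\qquad\text{and}\qquad
 H-2\alpha\sigma\nu\,\hat k\otimes\hat k,
\]
up to $D^C\ell$, with an exponent independent of $\ell$, and up to
$D^C\varepsilon$. Where $\alpha\ne0$ we may replace $H$ by $H(t,0)$ at
the cost of another $D^C\ell$. The second expression is then a convex
combination of two matrices bounded by $h\Id$ in
\eqref{eq:step-hessian}. We fix $\ell$, and then $C_0$, so that the
total of all these errors is at most $1/(4D)$.

Thus $\nabla Y$ is $\lambda^C$-admissible. By \eqref{eq:residual} and
Lemma~\ref{lem:exact}, there is an Euler flow $\tilde X=Y+\xi_{\rm c}$
with $\xi_{\rm c}$ and $\nabla\xi_{\rm c}$ at most
$\lambda^C\varepsilon$ in $\norm\cdot_{\lambda^{-C},2}$. For large
$C_0$ this gives the bound on $\tilde F$, and the preceding estimates
give (S1) and (S2). On $\mathcal U$ we have
$\tilde X-X=\bar\xi+\xi_{\rm c}$, so \eqref{eq:iterate} gives (S3).
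If $X$ is odd, every operation above commutes with the reflection
$(y,s)\mapsto(-y,-s)$, and $\tilde X$ is odd. This proves
Proposition~\ref{prop:step}.\qed

\section{A sequence of exact solutions}\label{sec:tower}

We use the parameters \eqref{eq:schedule}. From here on $M_n$, $H_n$
and $\omega_n$ belong to the Euler flow $X_n$.

\begin{theorem}\label{thm:tower}
Let $v$ be a divergence-free trigonometric polynomial, and let $\Theta$
be large in terms of $v$. There are Euler flows $X_n$, $n\ge0$, with
the following properties.
\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=*]
\item $X_0=y+tTv(y)+O_v(T^2)$ in $C^2_tC^1_y$.
\item $X_n$ is obtained from $X_{n-1}$ by Proposition~\ref{prop:step},
with $D=D_n$, $\lambda=\lambda_n$ and
$\varepsilon\le\exp(-(\log\lambda_n)^{4/3})$. For $n\le3$ the wave has
$t_0=-1$ and strength at most $R_1^C$. For $3j<n\le3j+3$, $j\ge1$, it
has $t_0=-\tau_j$ and strength at most $N_j^C/\tau_j$.
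\item For $j\ge1$ there is a rotation $Q_j$ with
$|\tau_jQ_j^TM_{3j}(\tau_jt,0)Q_j-M^{R_j}(t)|\le R_j^{-K}$ on $I$.
\item For $j\ge1$, $H_{3j}\le h_j(t)\Id$, where $h_j\ge0$ and
$\int_I|t|h_j\dd t\le\frac12-2^{-j-1}$.
\item For $j\ge1$, $|\omega_{3j+3}(t,0)|\ge N_j^{-C}/\tau_j$ on
$[-\tau_j,0]$.
\end{enumerate}
If $v$ is odd, then all $X_n$ are odd.
\end{theorem}
\begin{proof}
By \eqref{eq:schedule}, $\lambda_n\ge D_n^{C_0}$ and
$\lambda_n^{C_0}=D_{n+1}$. So the Gevrey bound produced by one step is
the one required by the next. Also $D_n\ge(\log\lambda_n)^2$, so the
term $e^{-D_n}$ is compatible with (T2), and the bound in (T2) implies
$\varepsilon\le\lambda_n^{-C_0}$.

\smallskip\noindent\emph{1. The initial flow.}
The map $Y=y+tTv(y)$ has $Y_{tt}=0$. Since $\diver v=0$, it also has
$\det\nabla Y=1+O_v(T^2)$. Lemma~\ref{lem:exact}, with $D$ depending
only on $v$, gives $X_0$ and (T1). For large $\Theta$ we have
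$\norm{F_0}_{1/D_1,2}\le D_1$ and $|M_0|+|H_0|\le T^{1/2}$.

\smallskip\noindent\emph{2. The first three waves.}
Take the three waves that build $M^{R_1}$ in \eqref{eq:model}. At step
$n\le3$ use the wave over $M_{n-1}(\cdot,0)$ with the same initial
value as the $n$th of them, with $t_0=-1$ and $\chi=1$. We have
$1/D_n\le T$. Lemma~\ref{lem:stable}(b) and (S1) therefore show
successively that the central gradients and the couplings differ from
those of the model by at most $R_1^CT^{1/2}$. The couplings
\eqref{eq:model-couplings} are nonnegative, so \eqref{eq:step-hessian}
holds with $h=R_1^CT^{1/2}$. Since $R_1$ is comparable to $\Theta^3$,
a large $K_2$ gives (T3) and (T4) for $j=1$, with $Q_1=\Id$.

\smallskip\noindent\emph{3. The waves of stage $j$.}
Suppose that (T3) and (T4) hold for $j$. Apply Lemma~\ref{lem:amplify}
to the background $\tau_jQ_j^TM_{3j}(\tau_jt,0)Q_j$. It gives a regular
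wave of size $P=R_j^C$. Since $R_{j+1}\le R_j^2$, we can fix $K_1$ so
that Proposition~\ref{prop:return} applies with $\delta=\delta_j$,
$N=N_j$ and $R=R_{j+1}$, and so that the error in its part (d) is at
most $\frac12R_{j+1}^{-K}$.

Undo the rotation and the scaling: a wave $(k,a)$ on $I$ becomes
$(Q_jk(t/\tau_j),\tau_j^{-1}Q_ja(t/\tau_j))$ on $[-\tau_j,0]$. We
obtain three \emph{reference waves} of size $(N_j/\tau_j)^C$ and
strength at most $N_j^C/\tau_j$. Their reference Hessians are at most
\[
 H_{3j}(t,0)+h_j^*(t)\Id,\qquad h_j^*(t)=\tau_j^{-2}h_*(t/\tau_j).
\]
Extend $h_j^*$ by zero. The weighted integral is invariant under this
scaling, so $\int_I|t|h_j^*\le N_j^{-1/2}$.

\smallskip\noindent\emph{4. Adding them to the flow.}
At step $n=3j+i$, $1\le i\le3$, use the wave over $M_{n-1}(\cdot,0)$
that agrees at $t_0=-\tau_j$ with the $i$th reference wave. Let $\chi$
vanish for $t\le-\frac34\tau_j$ and equal one for $t\ge-\frac12\tau_j$,
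with $|\chi'|\le C/\tau_j$.

By Lemma~\ref{lem:stable}(b), (S1) and induction on $i$, the central
gradient and Hessian on $[-\tau_j,0]$, as well as the terms
$a\otimes k$ and $\sigma\nu\,\hat k\otimes\hat k$, differ from their
reference values by at most
\begin{equation}\label{eq:errors}
 (N_j/\tau_j)^C/D_{3j+1}\le\tfrac1{10}\lambda_{3j}^{-1/2}.
\end{equation}
The inequality follows from Lemma~\ref{lem:parameters}, which also
shows that each wave has size $D_n$ and that $|\chi'|\le D_n$.
Together with (S2), \eqref{eq:errors} shows that
\eqref{eq:step-hessian} holds at all three steps with a function $h$
such that
\[
 h+1/D_n\le h_{j+1}:=h_j+h_j^*+\lambda_{3j}^{-1/2}.
\]
This function satisfies (T4), because
$N_j^{-1/2}+\lambda_{3j}^{-1/2}\le2^{-j-2}$.

Where $\chi<1$, Lemma~\ref{lem:amplify} and
Proposition~\ref{prop:return}(a) give
\[
 |a|\le(N_j/\tau_j)^Ce^{-c\sqrt{R_j}}
 \le\lambda_n\exp\bigl(-c(\log\lambda_n)^{3/2}\bigr).
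\]
This is the bound on $\varepsilon$ in (T2), so the three steps can be
carried out. Finally, \eqref{eq:errors} and parts (c) and (d) of
Proposition~\ref{prop:return} give (T5) for $j$ and (T3) for $j+1$,
with $Q_{j+1}=Q_jQ$.
\end{proof}

\section{The limit and its behavior at the singular time}\label{sec:limit}

\subsection{Convergence}

By (S3), $X_n$ and $\partial_tX_n$ converge uniformly on $I\times\T$,
to a map $X$ and its time derivative. A compact subset of
$(I\times\T)\setminus\{(0,0)\}$ lies in the set $\mathcal U$ of step
$n$ for all large $n$. For each $m$, the series
\[
 \sum_n\Bigl(D_n^{C(m+1)}\lambda_n^{-1}
 +\lambda_n^{C(m+1)}e^{-(\log\lambda_n)^{4/3}}\Bigr)
\]
converges, since $\log\lambda_n/\log D_n\to\infty$. Hence
\begin{equation}\label{eq:convergence}
 \partial_t^i\nabla^mX_n\to\partial_t^i\nabla^mX\quad(i\le2,\ m\ge0)
 \quad\text{locally uniformly away from }(t,y)=(0,0).
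\end{equation}
So $X$ satisfies \eqref{eq:lagrange} for $t<0$, and
$U=X_t\circ X^{-1}$ is a smooth solution of \eqref{eq:euler} on
$[-1,0)\times\T$.

Write $\alpha_n$, $a^{(n)}$ and $k^{(n)}$ for the data of step $n$. By
(S1), for $t<0$,
\begin{equation}\label{eq:sum}
 \Bigl|(\nabla U)\circ X-M_m-\sum_{n>m}\alpha_n\,a^{(n)}\otimes k^{(n)}\Bigr|
 \le\frac2{D_{m+1}}\qquad(m\ge0).
\end{equation}

\subsection{The rate}

Let $-\tau_j\le t<-\tau_{j+1}$. Then $\alpha_n=0$ for $n>3j+3$. By
\eqref{eq:sum} with $m=0$ and (T2),
$\norm{\nabla U(t)}_{L^\infty}\le N_j^C/\tau_j$. By \eqref{eq:sum} with
$m=3j+3$ and (T5), $|\curl U(t,X(t,0))|\ge N_j^{-C}/\tau_j$. Since
$\tau_j/N_j\le|t|\le\tau_j$, we conclude that
\begin{equation}\label{eq:rate-j}
 \frac{N_j^{-C}}{|t|}\le|\curl U(t,X(t,0))|
 \le2\norm{\nabla U(t)}_{L^\infty}\le\frac{N_j^C}{|t|}.
\end{equation}
For large $j$, \eqref{eq:logs} shows that $L'=\log(1/|t|)$ is at least
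$cj^2\log j$. Therefore
\begin{equation}\label{eq:loss}
 \log N_j\le Cj\log j\le C\sqrt{L'\log L'} .
\end{equation}

\subsection{Sobolev bounds}

The function $\alpha_n$ is supported in a set of labels of measure at
most $CD_n^{-3}$. By (T2) and Lemma~\ref{lem:parameters}, the strength
of wave $n$ is $D_n^{o(1)}$ as $\Theta+n\to\infty$. Thus, for every
$r<\infty$, \eqref{eq:sum} gives
\[
 \sup_{t<0}\norm{(\nabla U)\circ X-M_0}_{L^r}
 \le\frac2{D_1}+C\sum_{n\ge1}D_n^{-3/r+o(1)}<\infty .
\]
For fixed $r$ and $\Theta\to\infty$, the right side is $o(T)$. By (T1)
and (S3) we also have, uniformly,
\[
 X=y+o(1),\qquad X_t=Tv+o(T),\qquad M_0=T\nabla v+o(T).
\]
The maps $X(t,\cdot)$ preserve volume. Hence $U$ is bounded in every
$W^{1,r}$, and
\begin{equation}\label{eq:close}
 \sup_{t<0}\norm{T^{-1}U(t)-v}_{W^{1,r_0}}\to0\qquad(\Theta\to\infty).
\end{equation}

\subsection{Limits away from the singular point}

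Put $x_0=X(0,0)$, and let $K\subset\T\setminus\{x_0\}$ be compact.
Since $X$ is continuous, for $t$ near $0$ the preimages
$X(t,\cdot)^{-1}(K)$ lie in a fixed compact set of nonzero labels. On
that set, \eqref{eq:convergence} shows that $X$, $X_t$, $X_{tt}$ and
all their label derivatives are continuous up to $t=0$, and so is
$F^{-1}=\adj F$. In particular
$\partial_t(X^{-1})=-(F^{-1}X_t)\circ X^{-1}$ is bounded on $K$, so
$X^{-1}$ converges uniformly there as $t\uparrow0$.

Every spatial derivative of $U=X_t\circ X^{-1}$ and of
$\partial_tU+U\cdot\nabla U=X_{tt}\circ X^{-1}$ is a polynomial in
these continuous fields, composed with $X^{-1}$. Hence $U$ and
$\partial_tU$ converge in $C^m(K)$. Together with the bound in
$W^{1,2r}$, this gives convergence of $U(t)$ in $W^{1,r}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a translation we may assume $x_*=0$. After a Fourier truncation,
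which preserves oddness, we may assume that $v$ is a trigonometric
polynomial. For small $T$ take $\Theta=T^{-1/K_2}$, and set
\[
 u(t,x)=T^{-1}U\bigl(t/T-1,\,x+x_0\bigr),\qquad x(t)=X(t/T-1,0)-x_0 .
\]
This is a smooth solution of \eqref{eq:euler} on $[0,T)$. Estimates
\eqref{eq:rate-j} and \eqref{eq:loss} give (i), since
$\log(T/(T-t))\le L$. In particular the lifespan is exactly $T$. As
$x_0\to0$ when $T\to0$, \eqref{eq:close} gives the approximation in
(ii). The rest of (ii), and (iii), were proved above. If $v$ is odd,
then $X$ is odd, so $X(t,0)=0$ and $u$ is odd.
\end{proof}

\appendix
\section{Gevrey norms}\label{app:gevrey}

\begin{lemma}\label{lem:calculus}
Let $0<\rho'<\rho\le1$. The norms \eqref{eq:gevrey} satisfy
\[
 \norm{fg}_\rho\le C\norm f_\rho\norm g_\rho,\qquad
 \norm{\partial f}_{\rho'}\le C\rho(\rho-\rho')^{-2}\norm f_\rho .
\]
The operators $\PP$, $\nabla\Delta^{-1}$, $\nabla^2\Delta^{-1}$,
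$\av\cdot$ and $\partial_s^{-1}$ are bounded uniformly in $\rho$. If
$f^\circ$ is supported in $|y|\le1/4$ and $\Lambda=1+\lambda|k_*|$,
then $\norm{f^\natural}_{c\rho/\Lambda}\le C(\Lambda/\rho)^3\norm f_\rho$.
\end{lemma}
\begin{proof}
In dimension at most four, $H^3$ is an algebra and embeds in
$L^\infty$. The product bound follows from Leibniz' rule and
$\binom\beta{\beta'}\beta'!^2(\beta-\beta')!^2\le\beta!^2$. The
derivative bound follows from
$\sup_n(n+1)^2\theta^n\le C(1-\theta)^{-2}$ with $\theta=\rho'/\rho$.
The listed operators are bounded Fourier multipliers. Finally, expand
$(\nabla+\lambda k_*\partial_s)^\beta$ and use
$|\beta'|!\le3^{|\beta'|}\beta'!$. This gives
$|\partial^\beta f^\natural|\le C(C\Lambda/\rho)^{|\beta|}\beta!^2\norm f_\rho$,
and summation gives the last bound.
\end{proof}

\begin{lemma}\label{lem:lifting}
Consider one of the following linear problems, whose coefficients
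satisfy $\norm{c_l}_{1/D}\le D$:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\PP(c_2w_{tt}+c_1w_t+c_0w)=f$, with $\diver w=0$ and
$w(-1)=w(0)=0$;
\item $w_t=c_0w+f$, with $w(t_0)$ prescribed and with data supported in
a fixed closed set of labels;
\item $c_0w=f$.
\end{enumerate}
Suppose that it is uniquely solvable, and that the data bound $w$ with
constant $D$ in the norm $\sup_t\norm\cdot_{L^2}$. In case \textup{(a)}
this bound is to include $w_t$ and $w_{tt}$, and in case \textup{(b)}
the norms may carry a weight that depends only on time. Then the same
estimate holds in $\norm\cdot_\rho$, with constant $D^C$, for all
$\rho\le D^{-C}$.
\end{lemma}
\begin{proof}
Solutions with smooth data are smooth in $(y,s)$. In case (a) this
follows by taking difference quotients. The derivative
$\partial^\beta w$ solves the same problem, with the differentiated
data and with additional sources
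$\binom\beta{\beta'}\partial^{\beta'}c_l\,\partial^{\beta-\beta'}\partial_t^lw$,
$0<\beta'\le\beta$. Induction on $|\beta|\le3$ gives the estimate in
$H^3$ with constant $D^C$.

Now apply the $H^3$ estimate to each $\partial^\beta w$, multiply by
$\rho^{|\beta|}\beta!^{-2}$, and sum over $|\beta|\le n$. Let
$\Sigma_n<\infty$ be the resulting partial sum. In each additional
source at least one derivative falls on a coefficient, and
\[
 \sum_{\beta'\ne0}\frac{\rho^{|\beta'|}}{\beta'!^2}
 \sup_t\norm{\partial^{\beta'}c_l}_{H^3}\le\rho D\norm{c_l}_{1/D}\le\rho D^2 .
\]
Hence $\Sigma_n\le D^C\norm{\text{data}}_\rho+\rho D^C\Sigma_n$. For
small $\rho$ we absorb the last term and let $n\to\infty$.
\end{proof}

Case (c) gives the bound for $|\kappa|^{-2}$ in
Section~\ref{sec:step}. Its time derivatives are then bounded by the
product rule.

\section{The parameter inequalities}\label{app:parameters}

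\begin{proof}[Proof of Lemma~\ref{lem:parameters}]
By \eqref{eq:schedule}, $\log\lambda_n=\Theta\prod_{i\le n}(i+C_0^2)$.
Hence $\log\lambda_n\ge\Theta\,n!$, and $\log R_j$ and $\log N_j$ are
both comparable to $\log\Theta+j\log(j+1)$. For large $\Theta$,
\[
 (R_{j+1}/R_j)^{1/3}\le(3j+6+C_0^2)^3\le\Theta\,(3j+3)!\le R_j^{1/3},
\]
which gives $R_{j+1}\le R_j^2$. Also $N_j\ge R_j\ge4^{j+3}$. Next,
\[
 \log(N_j/\tau_j)=\sum_{i\le j}\log N_i\le Cj\bigl(\log\Theta+j\log(j+1)\bigr),
\]
and the ratio of this bound to $\Theta\,(3j)!$ tends to zero as
$\Theta+j\to\infty$. Finally, \eqref{eq:logs} follows from the
two-sided estimate for $\log N_i$ and
$\log(1/\tau_j)=\sum_{i<j}\log N_i$.
\end{proof}

\end{document}
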